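\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\hX}{\widehat X}
\newcommand{\hU}{\widehat U}
\newcommand{\hT}{\widehat T}
\newcommand{\VE}{V_{\mathrm E}}
\newcommand{\GFS}{G_{\mathrm{FS}}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
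\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\DHm}{DH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\lct}{lct}

\title[The YTD conjecture for Kähler--Ricci shrinkers]{The Yau--Tian--Donaldson Conjecture for Kähler--Ricci Shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Sun--Zhang that a polarized Fano fibration admits a Kähler--Ricci shrinker if and only if it is K-polystable, and that the shrinker is unique up to automorphisms. The total space may have klt singularities. When it is smooth, the metric is smooth and complete. Necessity and uniqueness were known for smooth total spaces, and the main new result is existence. The proof turns the shrinker equation into a weighted soliton equation on a compact log Fano pair, with a weight that vanishes to infinite order along a face of the moment polytope.
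\end{abstract}
\maketitle

\section{Introduction}

A \textbf{Kähler--Ricci shrinker} is a complete Kähler manifold $(X,\omega)$ with a function $f$ such that $\xi=J\nabla f$ is a holomorphic Killing field and
\begin{equation}\label{eq:shrinker}
\Ric_\omega+i\partial\bar\partial f=\omega .
\end{equation}
Sun and Zhang \cite{SZ} showed that $X$ is then the total space of a polarized Fano fibration $(\pi\colon X\to Y,\xi)$. They defined K-stability for such fibrations, allowing klt singularities, and proposed the following.

\begin{conj}[{\cite[Conjecture 1.2]{SZ}}]\label{conj}
For a polarized Fano fibration, K-polystability is necessary and sufficient for the existence of a possibly singular Kähler--Ricci shrinker with soliton field $\xi$. The shrinker is unique modulo automorphisms preserving $\xi$.
\end{conj}

Cifarelli and Esparza \cite{CE} proved necessity for smooth shrinkers whose Ricci curvature decays at infinity, and Esparza \cite{Esp} proved uniqueness in that class. Esparza and Zhang \cite{EZ} removed the curvature hypothesis from both results; see also \cite{CD}. Existence was known when $Y$ is a point \cite{HL,BLXZ} and when $X=Y$ \cite{CS,Li21}. Between these extremes it was known for examples with a large symmetry group, such as those of \cite{FIK,BCCD} and the recent toric and group compactification examples of \cite{CHTX,WZ}. We prove the whole conjecture.

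\begin{thm}\label{main}
Let $(\pi\colon X\to Y,\xi)$ be a polarized Fano fibration.
\begin{enumerate}
\item If it is K-polystable, it admits a singular Kähler--Ricci shrinker. If $X$ is smooth, this is a smooth complete shrinker.
\item If it admits a singular Kähler--Ricci shrinker, it is K-polystable.
\item Any two such shrinkers differ by an automorphism of $X$ preserving $\xi$.
\end{enumerate}
\end{thm}

Singular shrinkers are meant in the sense of Sun--Zhang, recalled in Definition~\ref{def:sing}. Parts (2) and (3) are new only for singular $X$. For singular $X$ we make no claim about the metric completion of $X_\reg$.

The proof moves the problem to a compact variety. The anticanonical cone over $X$ has a $\C^*$-quotient which is a log Fano pair $(Z,\Delta)$. A real hypersurface of the cone can encode both a metric on $-K_X$ and a metric on $-(K_Z+\Delta)$, and in this way \eqref{eq:shrinker} becomes a weighted soliton equation on $Z$. This is the change of Reeb field used for compact Sasaki manifolds in \cite{AC,AJL,Li21}, applied here to a vector on the boundary of the Reeb cone. The resulting weight vanishes on a face of the moment polytope, so the existence theory of \cite{HL,BLXZ} does not apply. The weighted energy does not control the usual one, and the solution is unbounded.

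We handle this in three steps. We first deduce from K-polystability a uniform inequality for valuations, using the methods of \cite{BLX,XZ,LXZ}. We then minimize the Ding functional by a version of the geodesic ray argument of \cite{BBJ,Li22,DZ}. Finally we prove a priori estimates in which the decay of the weight gives a term of favourable sign. They show that the minimizer defines a metric on all of $X$, and a Liouville argument gives completeness. Parts (2) and (3) follow the strategies of Berman \cite{Ber} and Berndtsson \cite{Bern}, adapted to unbounded potentials.

Here is a simple application. For smooth $X$, compare \cite{CHTX,WZ}.

\begin{cor}\label{cor:toric}
Let $X\to Y$ be a toric Fano fibration, possibly singular, over an affine toric variety with a torus-fixed point. Exactly one Reeb field in the Lie algebra of the torus is the soliton field of a singular Kähler--Ricci shrinker on $X$.
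\end{cor}

Section~\ref{sec:back} sets up the compact model, and Section~\ref{sec:tc} proves the uniform inequality. Section~\ref{sec:ding} produces a minimizer, whose regularity is the subject of Section~\ref{sec:reg}. Theorem~\ref{main} is proved in Section~\ref{sec:proof} and Corollary~\ref{cor:toric} in Section~\ref{sec:ex}.

\section{Background}\label{sec:back}

We write $dd^c=i\partial\bar\partial$ and $n=\dim X$. The letters $c,C$ denote positive constants. Degrees of sections of $\Q$-line bundles are taken sufficiently divisible. If $T$ is an algebraic torus, $T_c$ is its compact form and $\ft=\Lie T_c$. \emph{Invariant} means $T$-invariant for algebraic objects and $T_c$-invariant for functions and forms.

\subsection{Polarized Fano fibrations and K-stability}

A \textbf{polarized Fano fibration} is a projective morphism $\pi\colon X\to Y$ onto a normal affine variety, with $\pi_*\mathcal O_X=\mathcal O_Y$, $X$ klt and $-K_X$ relatively ample. It comes with an effective action of a torus $T$ and a \textbf{Reeb field} $\xi\in\ft$. The latter means that $\la\alpha,\xi\ra>0$ for the weight $\alpha$ of every nonconstant weight vector in $\mathcal O(Y)$.

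A \textbf{special test configuration} is a flat $T\times\C^*$-equivariant family of fibrations $\mathcal X\to\mathcal Y\to\C$, equivariantly trivial with fibre $X\to Y$ over $\C^*$, such that $\mathcal X$ is $\Q$-Gorenstein and $(X_0\to Y_0,\xi)$ is a polarized Fano fibration. Then $\mathcal Y$ is affine and $-K_{\mathcal X}$ is relatively ample \cite[\S3.1]{CE}. Let $b$ denote $\C^*$-weights, the coordinate $\tau$ on $\C$ having weight one. The Futaki invariant is
\[
\Fut_\xi(\mathcal X)=\lim_{m\to\infty}m^{-n}\sum_{\alpha,b}\frac bm\,e^{-\la\alpha,\xi\ra/m}\dim H^0(X_0,-mK_{X_0})_{\alpha,b}.
\]
The fibration is \textbf{K-polystable} if this is always nonnegative and vanishes only for product test configurations \cite[\S5]{SZ}.

We use Sun and Zhang's notion of weak solution in the form recorded in \cite[Definition 2.7]{XuZ}.

\begin{defn}\label{def:sing}
A \textbf{singular Kähler--Ricci shrinker} on $(X,\xi)$ is a pair $(\omega,f)$ as follows. The closed positive current $\omega$ is $\xi$-invariant, has locally bounded potentials, and is a Kähler form on $X_\reg$. The function $f$ is continuous, proper and bounded below on $X$. On $X_\reg$ it is smooth, $\xi=J\nabla f$, and \eqref{eq:shrinker} holds. Finally $\int|\nabla f|^ke^{-f}\omega^n<\infty$ for all $k\ge0$.
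\end{defn}

\subsection{A compact model}\label{ss:model}

Put
\[
R=\bigoplus_{m\ge0}H^0(X,-mK_X)=\bigoplus_{m,\alpha}R_{m,\alpha},\qquad \hX=\Spec R,\qquad \hT=\C^*\times T,
\]
where $m$ runs over all nonnegative integers. The total space $\Spec_X\bigoplus_m\mathcal O(-mK_X)$ of $K_X$ is locally a quasi-étale quotient of $X'\times\C$, with $X'$ an index one cover, so it is klt. Its canonical sheaf is trivialized by the exterior derivative $\Omega$ of the tautological $n$-form, which has weight $(1,0)$. The map from this total space to $\hX$ is projective and birational, and sends the zero section onto $Y\subset\hX$. Hence $\hX$ is klt and $\Omega$ trivializes $K_{\hX}$. In particular $\hX$ has canonical singularities.

Fix a rational Reeb field $\zeta\in\ft$ so small that $k=m+\la\alpha,\zeta\ra$ is positive on all nonzero weights of $R$. Write $R=\bigoplus R^k=\bigoplus R^k_\alpha$ for this grading, and let $\chi\subset\hT$ be the subtorus generated by $(1,\zeta)$. Set $Z=(\hX\setminus\{0\})/\chi$ and let $\Delta$ be the branch divisor. Since $\hX$ is klt and $\Omega$ has degree $k=1$, the pair $(Z,\Delta)$ is klt log Fano, and $L=-(K_Z+\Delta)$ satisfies $H^0(Z,kL)=R^k$ \cite{Kol}. As $T$ fixes $\Omega$, the weights $\alpha$ are those of the canonical linearization of $L$.

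Let $Z_\infty\subset Z$ be the image of $Y\setminus\{0\}$. Let $\hU\subset\hX$ be the complement of the zero section in $K_{X_\reg}$, and let $U=\hU/\chi\subset Z$. We regard $U$ as an orbifold.

Let $P\subset\ft^*$ be the moment polytope of $L$. It contains $0$ in its interior. Let $\DHm$ be its Duistermaat--Heckman probability measure. The function $\ell(y)=1-\la y,\zeta\ra$ takes the value $m/k$ at $y=\alpha/k$. So $\ell\ge0$ on $P$, and $\la y,\xi\ra>0$ on the face $P\cap\{\ell=0\}$. Define
\begin{equation}\label{eq:v}
v(y)=c_v\,\ell(y)^{-n-2}\exp\big(-\la y,\xi\ra/\ell(y)\big),\qquad \int_Pv\,d\DHm=1 .
\end{equation}
Extended by zero to $\{\ell\le0\}$, this is smooth on a compact convex neighbourhood $P'$ of $P$. We choose $P'$ so that $\la y,\xi\ra\ge c$ for $y\in P'$ with $\ell(y)\le c$.

We write the proof for $\dim Y>0$. If $Y$ is a point, take $\zeta=0$ and ignore all statements about $Z_\infty$.

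\subsection{PSh functions and hermitian metrics}

For $\eta\in\ft$ let $V_\eta$ be the real holomorphic vector field on $\hX$ whose flow $\sigma^\eta_t$ multiplies $|s|^2$ by $e^{t\la\alpha,\eta\ra}$ for $s\in R_{m,\alpha}$. On $X$ it is $-\frac12J\eta$. Define $\VE$ in the same way with the factor $e^{tm}$. Let $\Xi_\eta,\Xi_{\mathrm E}$ be the holomorphic fields with real parts $V_\eta,\VE$.

An invariant psh metric $e^{-\phi}$ on $-K_X$ is the same as a $\hT_c$-invariant psh function $F$ on $\hX\setminus Y$ with $\VE F=1$. Locally $F=\log|z_0|^2+\phi$, where $z_0$ is a fibre coordinate on $K_X$. We also write $e^{-\phi}$ for the associated measure. If $\omega=dd^c\phi$ is Kähler on $X_\reg$, then $f=V_\xi F$ satisfies $\xi=J\nabla f$, and \eqref{eq:shrinker} follows from
\begin{equation}\label{eq:MAX}
e^{-f}\omega^n=c\,e^{-\phi}.
\end{equation}

On $Z$, fix a basis $(s_i)$ of weight vectors of some $R^k$, with degrees $m_i$. Set
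\[
\GFS=\tfrac1k\log\sum_i|s_i|^2,\quad G_\infty=\tfrac1k\log\sum_{m_i>0}|s_i|^2,\quad \psi_\infty=G_\infty-\GFS\le0,\quad \varrho=2-\psi_\infty .
\]
The function $\psi_\infty$ lives on $Z$ and has poles exactly on $Z_\infty$. Let $\omega_0$ be the form on $Z$ induced by $dd^c\GFS$, and let $\nu_0$ be the corresponding adapted measure of $(Z,\Delta)$. Let $\cP$ be the set of invariant $\omega_0$-psh functions. For $\vp\in\cP$ put $G_\vp=\GFS+\vp$ and $\omega_\vp=\omega_0+dd^c\vp$, so that $(\VE+V_\zeta)G_\vp=1$. Where $\vp$ is smooth, its moment map is given by $\la\mu_\vp,\eta\ra=V_\eta G_\vp$. It takes values in $P$, because $G_\vp$ is convex along each $\sigma^\eta_t$ and is at most $\GFS+C$. Note that $\VE G_\vp=\ell(\mu_\vp)$. Direct computation gives
\begin{equation}\label{eq:flow}
\ell(\mu_{\psi_\infty})\ge c_0>0,\qquad \ell(\mu_0)\le Ce^{-c\varrho},\qquad\text{hence}\quad c\le\VE\psi_\infty\le C\ \text{ near }Z_\infty .
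\end{equation}

\begin{lem}\label{lem:twist}
Let $F$ and $G=G_\vp$ be as above and smooth on $\hU$. Suppose that they have the same zero set $\Sigma\subset\hU$ and that $\ell=\ell(\mu_\vp)>0$. On $\Sigma$ we have $\ell=(1+V_\zeta F)^{-1}$ and $f=\la\mu_\vp,\xi\ra/\ell$. Moreover:
\begin{enumerate}
\item $\omega>0$ if and only if $\omega_\vp>0$, and $|\Xi_\xi|_\omega^2=\ell^{-1}|\Xi_\xi+f\Xi_\zeta|^2_{\omega_\vp}$;
\item \eqref{eq:MAX} is equivalent to $v(\mu_\vp)\omega_\vp^n=c'e^{-\vp}\nu_0$ on $U$;
\item $\int_XH\,e^{-\phi}=c''\int_ZH\ell\,e^{-\vp}\nu_0$ for every $\hT_c$-invariant function $H$ on $\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
On $\Sigma$ we have $dG=\ell\,dF$, which gives the first two formulas. On the complex tangent space of $\Sigma$ we have $dd^cG=\ell\,dd^cF$. This space maps isomorphically to the tangent spaces of both quotients and contains $\Xi_\xi-f\Xi_{\mathrm E}$, which proves (1). It also follows that
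\[
i\partial G\wedge\bar\partial G\wedge(dd^cG)^n=\ell^{n+2}\,i\partial F\wedge\bar\partial F\wedge(dd^cF)^n\quad\text{on }\Sigma .
\]
After division by $\Omega\wedge\overline\Omega$, the two sides are constant multiples of $\omega_\vp^n/(e^{-\vp}\nu_0)$ and $\ell^{n+2}\omega^n/e^{-\phi}$. This proves (2). Finally, $e^{-\phi}$ and $e^{-\vp}\nu_0$ are the pushforwards from $\Sigma$ of the contractions of $\Omega\wedge\overline\Omega$ with $\VE$ and $\VE+V_\zeta$. Since $\VE-\ell(\VE+V_\zeta)$ is tangent to $\Sigma$, we get (3).
\end{proof}

\section{Test configurations}\label{sec:tc}

\subsection{Valuations}

A \emph{valuation} will mean a nontrivial invariant quasi-monomial valuation $w$ on $Z$. We write $A(w)$ for its log discrepancy with respect to $(Z,\Delta)$. Choose bases $(s_i)$ of $R^k$ which consist of weight vectors and are compatible with the filtration by $w$. The points $(\alpha_i/k,w(s_i)/k)$ equidistribute to a probability measure $\DHm_w$ on $P\times[0,\infty)$. Its support $K_w$ is compact and convex, and is the closure of the set of all such points. The measure is the image of Lebesgue measure on an Okounkov body under $(y,\lambda)$, where $y$ is linear and $\lambda\ge0$ is concave with infimum $0$. See \cite{BJ,BHJ,HL}.

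For a function $g$ on $P$ set $S_g(w)=\int\lambda\,g(y)\,d\DHm_w$. Put $\lambda_{\max}(w)=\max_{K_w}\lambda$ and
\begin{gather*}
\Lambda(w)=\max\{\lambda:(0,\lambda)\in K_w\}=\inf_{\eta\in\ft}\max_{K_w}\big(\lambda+\la y,\eta\ra\big)=\lim_k\max_{0\neq s\in R^k_0}\frac{w(s)}k,\\
\wid(w)=\inf_{\eta\in\ft}\operatorname*{osc}_{K_w}\big(\lambda+\la y,\eta\ra\big),\qquad S^\ep=(1-\ep)S_v+\ep\Lambda,\qquad \beta=A-S_v .
\end{gather*}
The expressions for $\Lambda$ agree because $0$ is interior to $P$. We use the following facts.
\begin{enumerate}
\item[(V1)] $\lambda_{\max}\le CA$ \cite{BJ}. Also $\lambda_{\max}\le CS_v$: by concavity, $\lambda\ge\lambda_{\max}/2$ on a set of measure at least $2^{-n}$, and $v>0$ almost everywhere.
\item[(V2)] For $\eta\in\ft$ the twist $w_\eta$ is a valuation or is trivial. The measure $\DHm_{w_\eta}$ is the image of $\DHm_w$ under $\lambda\mapsto\lambda+\la y,\eta\ra+A(w_\eta)-A(w)$ \cite{Li22,XZ}.
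\item[(V3)] On a fixed cone of monomial valuations, $|w(s)-w'(s)|\le Ck\|w-w'\|$ for all $0\ne s\in R^k$ \cite[Theorem B]{BFJ}. So $A$, $S_v$, $\Lambda$ and $\wid$ are continuous on the cone.
\end{enumerate}

For rational $\ep\in[0,1)$, a \emph{$(k,\ep)$-divisor} is a divisor
\[
D=\tfrac{1-\ep}k\sum_ic_i\dv(s_i)+\tfrac\ep k\dv(s)\sim_\Q L .
\]
Here $(s_i)$ is any basis of weight vectors of $R^k$ and $0\ne s\in R^k_0$. The rational numbers $c_i=(1+o(1))v(\alpha_i/k)/\dim R^k$ depend only on $k$ and $\alpha_i$, and sum to one. As $k\to\infty$,
\begin{equation}\label{eq:basis}
w(D)\le(1+o(1))S^\ep(w)\quad\text{uniformly in }w\text{ and }D .
\end{equation}
Indeed, as in \cite[\S2]{BJ}, the first sum is bounded by a Riemann sum for $\int\lambda v$ over the Okounkov body. Concave functions with values in $[0,1]$ are equicontinuous on compact subsets of the interior, so the error is $o(1)\lambda_{\max}(w)$, and (V1) applies. For fixed $w$, choosing $D$ compatibly with $w$ gives $w(D)\to S^\ep(w)$.

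\subsection{Passing between $X$ and $Z$}

Every nontrivial equivariant special test configuration of $(Z,\Delta)$, with its canonical linearization, is given by the filtration
\begin{equation}\label{eq:filt}
\cF^\lambda R^k=\{s:w(s)\ge\lambda+kA(w)\}
\end{equation}
of a divisorial valuation $w$ \cite{BHJ}. We call such $w$, and its positive multiples, \emph{special}.

\begin{prop}\label{prop:dict}
Every nontrivial special test configuration of $(X,\xi)$ is given by the filtration \eqref{eq:filt} of a special valuation $w$. Every special valuation has a positive multiple that arises in this way. The Futaki invariant is a positive multiple of $\beta(w)$. The Futaki invariant of the product configuration generated by $\eta\in\ft$ is a positive multiple of $\int\la y,\eta\ra v\,d\DHm$.
\end{prop}

\begin{proof}
Consider flat $\hT\times\C^*$-equivariant degenerations $\widehat{\mathcal X}=\Spec\mathcal R\to\C$ of $\hX$ such that $(\widehat{\mathcal X},\hX_0)$ is plt and $\Omega$ extends to an invariant generator of $K_{\widehat{\mathcal X}/\C}$. The ring $\mathcal R$ is the Rees algebra of a filtration of $R$. The ring $\gr R=\mathcal O(\hX_0)$ is a normal domain with the same $\hT$-weights as $R$.

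A special test configuration of $X$ gives such a degeneration, with $\mathcal R=\bigoplus_mH^0(\mathcal X,-mK_{\mathcal X/\C})$. Indeed $(\mathcal X,X_0)$ is plt by inversion of adjunction, and the argument of \S\ref{ss:model} applies to this pair. A special test configuration of $(Z,\Delta)$ gives one as well. Take its relative orbifold cone \cite{Kol,LWX} and, after a base change, twist the $\C^*$-action by $\chi$ to make $\Omega$ invariant.

Conversely, given $\widehat{\mathcal X}$, take $\Proj\mathcal R$ for the grading by $k$ or by $m$. Both are Seifert quotients of open subsets of $\widehat{\mathcal X}$, so they are plt with respect to the central fibre and the branch divisor. The form $\Omega$ identifies $\mathcal O(1)$ equivariantly with the relative log anticanonical bundle. The central fibre is not in the branch divisor, since $\hT$ acts effectively on $\hX_0$. So the branch divisor is the closure of $\Delta\times\C^*$ in the first case and is empty in the second. By adjunction we get special test configurations of $(Z,\Delta)$ and of $X$. In the second case $\mathcal Y$ is the spectrum of the degree $m=0$ part of $\mathcal R$, and $X_0\to Y_0$ is a fibration because $\gr R$ is normal.

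The weights $(m,\alpha,\lambda)$ of $\gr R$ are asymptotically distributed according to a linear image of Lebesgue measure on an $(n+1)$-dimensional Okounkov cone. Here $b=-\lambda$. Up to positive constants, $\Fut_\xi$ and $\beta(w)$ are the integrals of
\[
-\lambda\,m^{-n-2}e^{-\la\alpha,\xi\ra/m}
\]
over the slices $\{m=1\}$ and $\{k=1\}$. This function is homogeneous of degree $-(n+1)$, so the integral does not depend on the slice. The same computation treats product configurations.
\end{proof}

\subsection{Uniform stability}

A \emph{complement} of a log Fano pair $(Z,\Delta')$ is an effective $\Gamma\sim_\Q-(K_Z+\Delta')$ with $(Z,\Delta'+\Gamma)$ lc. We need four results from birational geometry.
\begin{enumerate}
\item[(B1)] There is $N\geq2$, depending only on $(Z,\Delta)$, such that every divisorial lc place of a complement is an lc place of a complement in $\frac1N|NL|$ \cite{Bir}, \cite[\S3]{BLX}.
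\item[(B2)] Suppose that a family of complements $\Gamma_b$ over a smooth connected base has a fibrewise log resolution. If $w_b$ is the family of lc places given by a toroidal divisor, then $S_1(w_b)$ is independent of $b$ \cite[\S4.1]{BLX}.
\item[(B3)] Given $n$ and a finite set $I\subset\Q$, there is $\ep_0>0$ with the following property. Let $Z'$ be of Fano type and dimension $n$, let $\Delta'\ge0$ have coefficients in $I$, and let $E$ be reduced. If $(Z',\Delta'+(1-\ep_0)E)$ has a complement, so does $(Z',\Delta'+E)$. This is the ACC for complementary thresholds \cite[\S8]{HLS}; see also \cite[\S2]{Bir}.
\item[(B4)] Let $w$ be monomial on a log smooth model $(Z',E)$ of $(Z,\Delta)$. Suppose that $w$ is an lc place of a complement whose strict transform on $Z'$ dominates an effective ample $\Q$-divisor containing no stratum of $E$. Then $\gr_w\bigoplus_kH^0(kL)$ is finitely generated and the induced degeneration is klt \cite[Theorem 4.2]{LXZ}. In particular, $w$ is special if it is divisorial.
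\end{enumerate}

The next lemma is the argument of \cite[Lemma 3.1]{LXZ}.

\begin{lem}\label{lem:lcplace}
Let $(Z,\Delta')$ be log Fano and $w$ quasi-monomial. If there are klt complements $\Gamma$ with $A_{\Delta'+\Gamma}(w)$ arbitrarily small, then $w$ is an lc place of a complement.
\end{lem}

\begin{proof}
Choose a log smooth model on which $w$ is monomial with $\Q$-independent positive weights. On its cone the functions $A_{\Delta'+\Gamma}$ are convex, homogeneous, and lie between $0$ and $A_{\Delta'}$. So they are uniformly Lipschitz on a conical neighbourhood of $w$. By Diophantine approximation \cite[Lemma 2.7]{LX}, $w$ is a positive combination of integral vectors $w_i$, each as close as we like to the ray through $w$. Hence $A_{\Delta'+\Gamma}(w_i)<\ep_0$ for all $i$, for suitable $w_i$ and $\Gamma$. Extract the corresponding divisors on a model of Fano type \cite{BCHM} and apply (B3). We get one complement for which all $w_i$ are lc places. By convexity $w$ is an lc place too.
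\end{proof}

Suppose that $(X,\xi)$ is K-polystable. Replace $T$ by a torus of maximal dimension that contains it and acts effectively on $X$. Product configurations and Proposition~\ref{prop:dict} give
\begin{equation}\label{eq:bary}
\int_Py\,v(y)\,d\DHm=0 .
\end{equation}

\begin{thm}\label{thm:unif}
In this situation there is $\ep\in(0,1)$ with $A(w)\ge S^\ep(w)$ for every valuation $w$.
\end{thm}

\begin{proof}
Put $\delta_\ep=\inf A/S^\ep$, and suppose that $\delta_\ep<1$ for all rational $\ep\in(0,1)$. By \eqref{eq:bary} we have $(0,S_v(w))\in K_w$. So $S_v\le\Lambda$ and $\delta_\ep\le\delta_0$.

\smallskip\noindent\textit{Step 1: There is $w$ with $A(w)/S_v(w)=\delta_0\le1$ and $\wid(w)>0$.}
Take a $(k,\ep)$-divisor $D$ compatible with a near-minimizer of $A/S^\ep$, with $k$ large. Then $\lct(D)\le\delta_\ep+o(1)<1$. A divisor on an equivariant log resolution that computes $\lct(D)$ is invariant and is an lc place of a complement. By \eqref{eq:basis} it is again a near-minimizer. So for $\ep_j\to0$ there are divisorial lc places of complements $w_j$ with
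\[
A(w_j)=1,\qquad 1/S^{\ep_j}(w_j)\le\delta_{\ep_j}+\min\{1/j,\,(1-\delta_{\ep_j})/2\}.
\]
By (V2) and \eqref{eq:bary}, the positive number $\kappa=S^{\ep_j}(w_j)-A(w_j)$ is unchanged by twisting. Therefore
\[
\frac{\kappa}{S^{\ep_j}((w_j)_\eta)}\le1-\delta_{\ep_j}\le\frac{2\kappa}{S^{\ep_j}(w_j)} .
\]
Thus $\lambda_{\max}((w_j)_\eta)\ge S^{\ep_j}((w_j)_\eta)\ge1/2$ for all $\eta$. Since $\min\lambda=0$ for every twist, $\wid(w_j)\ge1/2$.

By (B1), $w_j$ is an lc place of the lc pair $(Z,\Delta+\frac1N|\mathcal V_j|)$, where $\mathcal V_j=\{s\in R^N:w_j(s)\ge N\}$ is an invariant linear system. The lc places of such a pair are invariant and are monomial on an equivariant log resolution. They do not change when $|\mathcal V_j|$ is replaced by a general member. Invariant subspaces of $R^N$ form a family of finite type. After stratifying it and passing to étale covers, we may assume that the base ideal and a general member have a fibrewise log resolution whose strata have irreducible fibres. A subsequence of the $w_j$ then lies over one stratum and in one cone of the dual complex.

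Move $w_j$ in its family $w_{j,b}$. The log discrepancy is constant. Each dimension $\dim\{s\in R^k_\alpha:w_{j,b}(s)\ge\lambda\}$ is at least its value at a very general $b$. As $S_1(w_{j,b})$ is constant by (B2), so is $\DHm_{w_{j,b}}$. We may therefore assume that all $w_j$ lie over one point $b$. By (V3) a subsequential limit $w$ has the required properties. It is monomial on an equivariant log smooth model $\rho\colon(Z',E)\to Z$.

\smallskip\noindent\textit{Step 2: For every invariant effective $D\sim_\Q L$ there are $\gamma>0$ and a complement $\Gamma\ge\gamma D$ with $w$ as an lc place.}
Write $D=\frac1{k_0}\dv(s_0)$. Let $D_k$ be a $(k,0)$-divisor from a basis compatible both with $w$ and with the filtration by powers of $s_0$. For small $\theta>0$ and $i=\lfloor\theta k\rfloor$, the subspace $s_0^iR^{k-ik_0}$ carries at least half of the total weight $\sum c_i$. Hence $D_k\ge\gamma'D$ for large $k$, with $\gamma'>0$ fixed. By \eqref{eq:basis}, $\lct(D_k)\ge\delta_0-o(1)$, while $w(D_k)\to A(w)/\delta_0$. For rational $c<\delta_0$ and large $k$, adding a general ample divisor to $cD_k$ gives a klt complement. Its log discrepancy at $w$ is arbitrarily small when $c$ is close to $\delta_0$. Apply Lemma~\ref{lem:lcplace} to $\Delta'=\Delta+\gamma D$, with $\gamma\le\gamma'\delta_0/2$ rational.

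\smallskip\noindent\textit{Step 3: $w$ satisfies the hypothesis of (B4).}
Choose an invariant very ample divisor $H_0$ on $Z'$ that does not contain the centre of $w$. Since $\rho^*L$ is big, there is an invariant effective $H_1$ with $H_0+H_1=k_0\rho^*D$ for some $k_0$ and some $D$ as in Step 2. For general $H\in|H_0|$ put $D'=\frac1{k_0}\rho_*(H+H_1)$ and $\Gamma'=\Gamma+\gamma(D'-D)$. Log canonicity is open in families, so $\Gamma'$ is a complement. Also $w(D')=w(D)$, so $w$ is an lc place of $\Gamma'$. The strict transform of $\Gamma'$ dominates $\frac\gamma{k_0}H$.

\smallskip\noindent\textit{Step 4: Rational approximation.}
Let $\Pi$ be the smallest rational subspace containing $w$ in the span of its cone. For each section $s$, the function $w'\mapsto w'(s)$ is rational and linear on a neighbourhood of $w$ in $\Pi$. Hence all $w'\in\Pi$ near $w$ are lc places of $\Gamma'$, and the rational ones are special by (B4).

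By (B4) there are also finitely many weight vectors whose initial forms generate the graded ring of $w$. Monomials in them provide $w$-compatible bases of all $R^k$. Evaluating $w'$ on the corresponding $(k,0)$-divisors and passing to a subsequential limit, we get a linear function on $\Pi$ that is at most $S_v$ near $w$ and equals $S_v$ at $w$. So near $w$ the function $\beta$ is bounded above by a linear function whose value at $w$ is $\beta(w)\le0$. Hence there is a rational, and therefore special, $w'$ with $\beta(w')\le0$ and $\wid(w')>0$.

By Proposition~\ref{prop:dict} and K-polystability, the test configuration of $w'$ is a product. So $X_0\cong X$, equivariantly for the original torus. By maximality of $T$, a nontrivial subtorus of $T\times\C^*$ acts trivially on $X_0$. Thus $\lambda$ is an affine function of $y$ on $K_{w'}$. This says $\wid(w')=0$, a contradiction.
\end{proof}

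\section{The Ding functional}\label{sec:ding}

\subsection{Weighted energy}

Let $\cH\subset\cE^1\subset\cP$ be the smooth and the finite energy potentials. Every element of $\cP$ is a decreasing limit of elements of $\cH$ \cite{CGZ}. Put $\cL(\vp)=-\log\int e^{-\vp}\nu_0$ and $\mathsf V=\int\omega_0^n$. We use the following facts.
\begin{enumerate}
\item[(P1)] For $g\in C^\infty(P)$ and $\vp\in\cE^1$ there are a measure $\MA_g(\vp)$ and a number $E_g(\vp)$, both linear in $g$ \cite{BWN,HL}. The measure charges no pluripolar set, and it equals $\mathsf V^{-1}g(\mu_\vp)\omega_\vp^n$ where $\vp$ is smooth. The functional $E_g$ is its primitive with $E_g(0)=0$. It is continuous along decreasing sequences and affine along geodesics. If $g\ge0$, it is nondecreasing and $E_g(\psi)-E_g(\vp)\le\int(\psi-\vp)\MA_g(\vp)$. (The case $g>0$ implies the others by linearity.)
\item[(P2)] Two points of $\cE^1$ are joined by a unique geodesic, the upper envelope of the subgeodesics below them. The functional $\cL$ is convex along it \cite{Bern,BBEGZ}.
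\item[(P3)] Potentials of full Monge--Ampère mass have zero Lelong numbers on every resolution. On an $L^1$-compact set of them, $\vp\mapsto e^{-\vp}$ is continuous into $L^p$ for all $p<\infty$, for $\nu_0$ and for any other tame measure \cite[\S1]{BBEGZ}.
\item[(P4)] Normalize generic Lelong numbers by $w(\log|s|^2)=w(s)$. If $\psi\in\cP$ and $\sup w(\psi)/A(w)<1$ over divisorial valuations, then $\cL(\psi)>-\infty$ \cite[Appendix B]{BBJ}. Invariant valuations suffice, because the multiplier ideals of multiples of $\psi$ on an equivariant resolution are invariant.
\end{enumerate}

Extend $E_v$ to $\cP$ by $E_v(\vp)=\inf\{E_v(\psi):\vp\le\psi\in\cH\}$. By Hartogs' lemma it is upper semicontinuous in $L^1$. On $\{E_v>-\infty\}$ define the \textbf{Ding functional}
\[
\cD=\cL-E_v .
\]

\begin{lem}\label{lem:mass}
For every $\kappa>0$ there is $c(\kappa)>0$ with the following property. If $0\ge\psi\in\cP$ has non-pluripolar mass at most $(1-\kappa)\mathsf V$, then $E_v(\max\{\psi,-t\})\le-c(\kappa)t$ for all $t>0$. Moreover there is $\kappa_0>0$ such that this mass bound holds with $\kappa=\kappa_0$ whenever $w(\psi)\ge A(w)/2$ for some divisorial $w$.
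\end{lem}

\begin{proof}
Let $\psi_t=\max\{\psi,-t\}$. The measure $\MA_1(\psi_t)$ gives mass at least $\kappa$ to $\{\psi\le-t\}$. Hence $E_1(\psi_t)\le-\kappa t/(n+1)$. Since $v>0$ almost everywhere, there are $K>0$ and a smooth $g\ge0$ with $1\le Kv+g$ and $\int g\,d\DHm\le\kappa/(2n+2)$. As $-t\le\psi_t\le0$,
\[
KE_v(\psi_t)\le E_1(\psi_t)-E_g(\psi_t)\le-\kappa t/(2n+2).
\]
For the second claim put $\lambda_0=w(\psi)$. The normalized mass of $\psi$ is at most $\operatorname{vol}(L-\lambda_0w)/\operatorname{vol}(L)=\DHm_w(\lambda\ge\lambda_0)$ \cite{BEGZ}. Take an Okounkov body whose first coordinate is $w$, and shrink it towards a point where this coordinate vanishes. This shows that $\DHm_w(\lambda\ge\lambda_0)\le1-(\lambda_0/\lambda_{\max})^n$. Now use (V1).
\end{proof}

So every $\vp$ with $E_v(\vp)>-\infty$ has full mass. The sets $\{\sup\vp=0,\ E_v\ge-C\}$ are compact, and by (P3) the functional $\cL$ is continuous on them. In particular, $\cD$ has the same infimum on $\cH$ as on its whole domain.

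\subsection{Geodesic rays}

For $\eta\in\ft$ define $\eta\cdot\vp$ by $G_{\eta\cdot\vp}=G_\vp\circ\sigma_1^\eta$. This action preserves $\cL$, and under \eqref{eq:bary} it preserves $E_v$. For a divisorial valuation $w$ set
\[
r_t={\sup}^*\Big\{\tfrac1k\big(\log|s|^2+t\,w(s)\big)-\GFS\ :\ s\in R^k\text{ a weight vector},\ |s|^2\le e^{k\GFS}\Big\}.
\]
This is the geodesic ray of the filtration of $w$. (Restricting to weight vectors does not change the envelope, as one sees by decomposing high powers of a section.) By \cite{RWN,DZ}, applied on a resolution, $r_t$ is bounded for each $t$, $r_0=0$, and $E_1(r_t)=tS_1(w)$. Moreover, for $0\ge\psi\in\cP$,
\begin{equation}\label{eq:ray}
w(\psi)\ge\lambda\iff\psi+t\lambda\le r_t\ \text{ for all }t\ge0 .
\end{equation}

\begin{lem}\label{lem:ray}
We have $E_g(r_t)=tS_g(w)$ for all $g\in C^\infty(P)$, and $\sup\,(t\eta)\cdot r_t\le t\max_{K_w}(\lambda+\la y,\eta\ra)$.
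\end{lem}

\begin{proof}
The second claim holds for each function in the envelope. For the first, let $g\ge0$ and let $\cF_k$ be the filtration generated by $w|_{R^k}$. Up to a constant, $r_t$ dominates the Fubini--Study ray of $\cF_k$, along which $E_g$ has slope $S_g(\cF_k)$ \cite[\S5]{HL}. By Fujita approximation \cite{BJ},
\[
0\le S_g(w)-S_g(\cF_k)\le\max g\cdot\big(S_1(w)-S_1(\cF_k)\big)\to0 .
\]
So $E_g(r_t)\ge tS_g(w)$. The inequalities for $g$ and for $\max g-g$ add up to an equality, so both are equalities.
\end{proof}

\subsection{Existence of a minimizer}

\begin{thm}\label{thm:min}
If \eqref{eq:bary} and the conclusion of Theorem~\ref{thm:unif} hold, then $\cD$ has a minimizer.
\end{thm}

\begin{proof}
Take a minimizing sequence $\vp_j\in\cH$ with $\cD(\vp_j)\le\cD(0)$. The function $\eta\mapsto\sup\eta\cdot\vp_j$ is proper, since $0$ is interior to $P$. So we may normalize $\vp_j$ by
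\[
0=\sup\vp_j\le\sup\eta\cdot\vp_j\quad\text{for all }\eta\in\ft .
\]
If $t_j=-E_v(\vp_j)$ has a bounded subsequence, any limit point of it is a minimizer. Suppose that $t_j\to\infty$.

\smallskip\noindent\textit{Step 1: A destabilizing ray.}
Let $\vp_{j,t}\le0$, for $0\le t\le t_j$, be the geodesic from $0$ to $\vp_j$. Then $E_v(\vp_{j,t})=-t$, and $\cL(\vp_{j,t})\le\cL(0)-t$ by convexity of $\cD$. The path $(t\eta)\cdot\vp_{j,t}$ is the geodesic from $0$ to $\psi=(t_j\eta)\cdot\vp_j$. It dominates the subgeodesic $\psi-(1-t/t_j)\sup\psi$, so its supremum is nonnegative. A subsequence converges in $L^1_{\mathrm{loc}}$ to a subgeodesic ray $\vp_t\le0$. For almost every $t$ and all $\eta$,
\begin{equation}\label{eq:limit}
E_v(\vp_t)\ge-t,\qquad \cL(\vp_t)\le\cL(0)-t,\qquad \sup\,(t\eta)\cdot\vp_t\ge0 .
\end{equation}
For $\tau\le0$ let $\hat\vp_\tau=\inf_{t>0}(\vp_t-t\tau)\le0$. By Kiselman's minimum principle and $\sup\vp_t=0$, it lies in $\cP$. It is concave and nonincreasing in $\tau$, and $\vp_t=\sup_{\tau\le0}(\hat\vp_\tau+t\tau)$.

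\smallskip\noindent\textit{Step 2: Choice of a valuation.}
For $\tau>-1$, the inequality $\cL(\vp_t)\ge t\tau+\cL(\hat\vp_\tau)$ and \eqref{eq:limit} force $\cL(\hat\vp_\tau)=-\infty$. On the other hand $\vp_t\le\max\{\hat\vp_{-K},-Kt\}$ for every $K>0$. If $K>\max\{1,1/c(\kappa_0)\}$, then Lemma~\ref{lem:mass} and \eqref{eq:limit} give $w(\hat\vp_{-K})\le A(w)/2$ for all divisorial $w$.

Fix $-1<\tau_1<\tau_0<-1+\ep$, and write $\tau_1=\theta\tau_0-(1-\theta)K$ with $\theta\in(0,1)$. By (P4) there is a divisorial $w$ such that the convex nondecreasing function $N(\tau)=w(\hat\vp_\tau)$ satisfies $N(\tau_1)\ge\frac{1+\theta}2A(w)$. Convexity gives $N(\tau_0)\ge A(w)>N(-K)$. So after rescaling $w$ we may assume that $1$ is a subgradient of $N$ at $\tau_0$. With $a=\tau_0-N(\tau_0)$ we then have
\[
N(\tau)\ge\tau-a\quad\text{for all }\tau\le0,\qquad A(w)+a\le\tau_0 .
\]

\smallskip\noindent\textit{Step 3: Contradiction.}
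By \eqref{eq:ray}, $\vp_t\le r_t+ta$. Lemma~\ref{lem:ray} and \eqref{eq:limit} give $S_v(w)+a\ge-1$ and $\Lambda(w)+a\ge0$. Hence
\[
\tau_0\ge A(w)+a\ge(1-\ep)(S_v(w)+a)+\ep(\Lambda(w)+a)\ge-1+\ep ,
\]
contrary to the choice of $\tau_0$.
\end{proof}

\section{Regularity}\label{sec:reg}

In this section we assume neither stability nor maximality of $T$.

\subsection{A comparison lemma}

Take a $\hT$-equivariant log resolution of $\hX\setminus\{0\}$, by blow-ups away from $\hU$, on which the complement of $\hU$ is a divisor. Its quotient by $\chi$ is a projective orbifold $M\supset U$ mapping to $Z$. Smoothness on $M$ refers to orbifold charts. Subtracting a suitable effective divisor with support $M\setminus U$ from $L$ gives an ample class. So there are an invariant Kähler form $\omega_M$ and $0\ge\psi_M\in\cP$, smooth on $U$ and tending to $-\infty$ along $M\setminus U$, with $\omega_0+dd^c\psi_M=\omega_M$ on $U$. Put $\psi_*=\frac12(\psi_\infty+\psi_M)$ and $dV=\omega_M^n$. Since $\hX$ is canonical,
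\[
\nu_0=e^{\psi^+}dV,\qquad \psi^+=\sum a_i\log|\varsigma_i|^2+\text{smooth},\qquad a_i\ge0,
\]
where the $\varsigma_i$ define invariant divisors in $M\setminus U$.

For large $j$ let $\omega_j=\omega_0+\omega_M/j$. Equip it with the moment map $\mu_0+\mu_M/j$, where the moment map $\mu_M$ of $\omega_M$ is translated so that $\la\mu_M,\zeta\ra<0$. Its moment polytope lies in $P'\cap\{\ell>0\}$. Let $\vartheta$ denote either $\omega_0$ or some $\omega_j$. We write $\vartheta_u$ and $\mu_u$ for the form and moment map of a $\vartheta$-psh function $u$. In both cases $\ell(\mu_{\psi_\infty})\ge c_0$.

We use the theorems of Yau and Kołodziej in their uniform version for degenerating classes \cite{EGZ,DP}, whose proofs apply unchanged to orbifolds.
\begin{enumerate}
\item[(Y)] There is $C_1$, independent of $j$, with the following property. For every smooth invariant $H\ge0$ on $M$ with $\|H\|_{L^{3/2}}\le1$, there is an invariant $\vartheta$-psh function $\theta$, smooth on $U$, with $-C_1\le\theta\le0$ and $\vartheta_\theta^n\ge C_1^{-1}H\,dV$ on $U$.
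\end{enumerate}
Comparison with an auxiliary solution of this kind is a device from \cite{GL}.

\begin{lem}\label{lem:C0}
Let $u$ be invariant, $\vartheta$-psh and smooth on $U$, with $\sup u=0$. Suppose that $v(\mu_u)\vartheta_u^n\le g\,dV$ on $U$, where $g\in L^2$ is invariant, positive and continuous on $U$. Suppose also that $u\ge s\psi_\infty-C_s$ for every $s>0$. Then
\[
u\ge-C\log\varrho ,
\]
where $C$ depends only on a bound for $\|g\|_{L^2}$. If $\vartheta=\omega_0$, then $u\in\cE^1$ and $u$ is continuous on $Z\setminus Z_\infty$.
\end{lem}

\begin{proof}
We use two barriers $b\le1$, each built from a function $\theta$ as in (Y). For $0<\delta\le\frac12$ the function $u-(1-\delta)b-\delta\psi_*$ tends to $+\infty$ along $M\setminus U$. So it has a minimum point $x$, which lies in a compact set $K_\delta\subset U$ independent of $\theta$. At $x$,
\begin{equation}\label{eq:touch}
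\mu_u=(1-\delta)\mu_b+\delta\mu_{\psi_*},\qquad \vartheta_u\ge\tfrac12\vartheta_b .
\end{equation}

By Skoda's uniform integrability theorem, there is a uniform $\ep>0$ with $\|e^{-\ep(u+\psi_\infty)}\|_{L^6}\le C$. So we may choose $H\ge cg\,e^{-\ep(u+\psi_\infty)}$ on $K_\delta$. For $K\ge1$ to be fixed, set
\[
b=\theta-K\log t,\qquad t=\theta-\psi_\infty+C_1+2K,\qquad s=K/t\in(0,\tfrac12].
\]
Then $\vartheta_b\ge(1-s)\vartheta_\theta$ and $\mu_b=(1-s)\mu_\theta+s\mu_{\psi_\infty}$. Hence $\ell(\mu_u)\ge c_0s/2$ at $x$. Since $v\ge ce^{-C/\ell}$, we get $v(\mu_u)\ge ce^{-Ct/K}\ge c'e^{\ep\psi_\infty}$ at $x$, for $K$ large and uniform. Now \eqref{eq:touch} gives $g\ge cg\,e^{-\ep u}$ at $x$, that is, $u(x)\ge-C$. Therefore $u\ge(1-\delta)b+\delta\psi_*-C$ everywhere. Letting $\delta\to0$ proves the bound.

Let $\vartheta=\omega_0$. The capacity of $\{\psi_\infty<-t\}$ is $O(1/t)$, so that of $\{u<-t\}$ decays exponentially. This implies $u\in\cE^1$ \cite[\S2]{BBGZ}.

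For continuity, take $u_i\in\cH$ decreasing to $u$ with $u_i\le1$, and fix $0<s<\frac12$. The $L^{3/2}$ norm of $g$ on $B_i=\{u\le u_i-s\}$ tends to zero. So we may choose $H\ge N_ig$ on $B_i\cap K_\delta$, where $N_i\to\infty$ is independent of $\delta$. Put $b=(1-2s)u_i+s\theta+s\psi_\infty$. By \eqref{eq:touch}, $g\ge c(s)H$ at $x$, so $x\notin B_i$ for large $i$. Since $2u-\psi_\infty$ and $u-\psi_*$ are bounded below, the minimum value is at least $-Cs-C\delta$. Letting $\delta\to0$, we find $u\ge(1-2s)u_i+s\psi_\infty-Cs$ for large $i$. So $u_i\to u$ locally uniformly on $Z\setminus Z_\infty$.
\end{proof}

\subsection{Regularity of minimizers}

\begin{thm}\label{thm:reg}
Let $\vp$ minimize $\cD$, with $\sup\vp=0$. Then $\vp$ lies in $\cE^1$, is continuous on $Z\setminus Z_\infty$, and is smooth with $\omega_\vp>0$ on $U$. It satisfies
\begin{equation}\label{eq:soliton}
\MA_v(\vp)=e^{\cL(\vp)-\vp}\nu_0,\qquad(\mu_\vp)_*\MA_v(\vp)=v\DHm ,
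\end{equation}
and on $U$,
\begin{equation}\label{eq:est}
-C\log\varrho\le\vp\le C-c\log\varrho,\qquad c\varrho^{-1}\le\ell(\mu_\vp)\le C\varrho^{-1/2},\qquad|\Xi_\eta|^2_{\omega_\vp}\le|\eta|^2e^{C\varrho}.
\end{equation}
These constants, and the $C^k$ bounds for $\vp$ on compact subsets of $U$, depend only on a lower bound for $E_v(\vp)$.
\end{thm}

\begin{proof}
Take $\vp_j\in\cH$ decreasing to $\vp$ with $\vp_j\le1$. Let $\psi_j^+$ be obtained from $\psi^+$ by replacing $|\varsigma_i|^2$ with $|\varsigma_i|^2+1/j$. Then $dd^c\psi_j^+\ge-C\omega_M$, and $V_\eta\psi_j^+$ and $V_\eta\vp_j$ are uniformly bounded. We solve
\begin{equation}\label{eq:approx}
v(\mu_{u_j})(\omega_j+dd^cu_j)^n=c_je^{\psi_j^+-\vp_j}dV,\qquad\sup u_j=0 ,
\end{equation}
for smooth invariant $u_j$ on $M$, where $c_j$ equalizes the total masses. For fixed $j$ the weight is smooth and positive on the moment polytope, so this is the weighted Calabi--Yau equation of \cite{Zhu,BWN,HL}. It is solved on the orbifold $M$ by the continuity method. The zero order estimate is Yau's, and the Laplacian estimate is the one for $Q_2$ in Step 2 below, with $\psi_*$ replaced by $0$.

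\smallskip\noindent\textit{Step 1: $u_j\to\vp$.}
By (P3), the right side of \eqref{eq:approx} divided by $\mathsf V$ converges in $L^2(dV)$ to $\nu=e^{\cL(\vp)-\vp}\nu_0$. Lemma~\ref{lem:C0} gives $u_j\ge-C\log\varrho$. Let $u\in\cP$ be a limit point of the $u_j$. Let $E^j$ be the $v$-weighted energy for $\omega_j$. For $\psi\in\cH$, concavity gives
\[
E^j(u_j)-E^j(\psi)\ge\mathsf V^{-1}\int(u_j-\psi)\,c_je^{\psi_j^+-\vp_j}dV .
\]
We have $E^j(\psi)\to E_v(\psi)$, and hence $\limsup E^j(u_j)\le E_v(u)$ by Hartogs' lemma and monotonicity. Letting $j\to\infty$ and then $\psi\downarrow\vp$, and applying Jensen's inequality, we obtain
\[
E_v(u)-E_v(\vp)\ge\int(u-\vp)\,d\nu\ge-\log\int e^{\vp-u}d\nu=\cL(u)-\cL(\vp).
\]
Since $\vp$ is a minimizer, equality holds in Jensen's inequality. So $u=\vp$. In particular $\vp_j\ge\vp\ge-C\log\varrho$.

\smallskip\noindent\textit{Step 2: Second order estimates.}
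Write $\omega=\omega_j+dd^cu_j$, $\mu=\mu_{u_j}=(\mu_a)$ in a basis of $\ft$, $\ell=\ell(\mu)$ and $h=\log v$. The linearization of \eqref{eq:approx} is $\Box=\Delta_\omega+h_a(\mu)V_a$, where $\Delta_\omega=\tr_\omega dd^c$. Differentiating \eqref{eq:approx} along $V_a$ gives $|\Box\mu_a|\le C$. On $P'\cap\{\ell>0\}$,
\[
|dh|\le C\ell^{-2},\qquad \operatorname{Hess}h\le C\big(\ell^{-3}d\ell^2+\ell^{-1}|dy|^2\big).
\]
The function $\Theta=K(1+|y|^2)/\ell$ has Hessian at least $cK(\ell^{-3}d\ell^2+\ell^{-1}|dy|^2)$. Fix $K$ so that $\operatorname{Hess}\Theta\ge\operatorname{Hess}h$. Put
\[
N_1=1+\sum_a|\Xi_a|_\omega^2,\qquad N_2=\tr_{\omega_M}\omega,\qquad \gamma=\Theta_{ab}\,i\partial\mu_a\wedge\bar\partial\mu_b\ge0 .
\]
Since $|\partial\mu_a|_\omega=|\Xi_a|_\omega$ and $|d\Theta|\le C\ell^{-2}$, we have
\begin{equation}\label{eq:Theta}
\Box\,\Theta(\mu)\ge\tr_\omega\gamma-C\ell^{-2},\qquad\tr_\omega\gamma\ge c(N_1-1).
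\end{equation}

By \eqref{eq:approx} and $dd^c\mu_a=\mathrm{Lie}_{V_a}\omega$,
\[
\Ric_\omega\le C\omega_M+(\omega_0+dd^c\vp_j)+\gamma+h_a\,\mathrm{Lie}_{V_a}\omega .
\]
Insert this in the Bochner and Aubin--Yau inequalities
\[
\Delta_\omega\log N_1\ge-\frac{\sum_a\Ric_\omega(\Xi_a,\overline\Xi_a)}{N_1},\qquad\Delta_\omega\log N_2\ge-\frac{\tr_{\omega_M}\Ric_\omega}{N_2}-C\tr_\omega\omega_M .
\]
A nonnegative form contributes at most its $\omega$-trace to either fraction. The form $C\omega_M$ contributes at most a constant to the first. The term $h_a\mathrm{Lie}_{V_a}\omega$ contributes $h_aV_a\log N_1$ to the first, and $h_aV_a\log N_2+O(|dh|)$ to the second. As in \cite[Appendix B]{BBEGZ}, we move $\vp_j$ to the left and obtain
\begin{equation}\label{eq:N}
\begin{aligned}
\Box(\log N_1+\vp_j)&\ge-\tr_\omega\omega_0-\tr_\omega\gamma-C\ell^{-2},\\
\Box(\log N_2+\vp_j)&\ge-C\tr_\omega\omega_M-\tr_\omega\gamma-C\ell^{-2}.
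\end{aligned}
\end{equation}

The decay of $v$ now gives a good term. If $y,y'\in P'$, $\ell(y)>0$ and $\ell(y')\ge c_0/2$, then
\[
dh_y(y-y')=-(n+2)\frac{\ell(y)-\ell(y')}{\ell(y)}-\frac{\la y,\xi\ra\ell(y')-\ell(y)\la y',\xi\ra}{\ell(y)^2}\le C-\frac c{\ell(y)^2},
\]
because $\la y,\xi\ra\ge c$ when $\ell(y)$ is small. Taking for $y'$ the moment maps of $\frac12\psi_\infty$ and $\psi_*$ gives
\begin{equation}\label{eq:barrier}
\begin{aligned}
\Box(u_j-\tfrac12\psi_\infty)&\le C-\tfrac12\tr_\omega\omega_0-c\ell^{-2},\\
\Box(u_j-\psi_*)&\le C-\tfrac12\tr_\omega\omega_M-c\ell^{-2}.
\end{aligned}
\end{equation}
For a large uniform $B$ set
\[
Q_1=\log N_1+\vp_j+2\Theta(\mu)-B(u_j-\tfrac12\psi_\infty),\quad Q_2=\log N_2+\vp_j+\Theta(\mu)-B(u_j-\psi_*).
\]
By \eqref{eq:Theta}, \eqref{eq:N} and \eqref{eq:barrier},
\[
\Box Q_1\ge cN_1+\ell^{-2}-C,\qquad\Box Q_2\ge\tr_\omega\omega_M+\ell^{-2}-C .
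\]
Each $Q_i$ attains its maximum away from the poles of its barrier. At the maximum of $Q_1$, both $N_1$ and $\ell^{-1}$ are bounded. At the maximum of $Q_2$, both $\tr_\omega\omega_M$ and $\ell^{-1}$ are bounded, so $N_2\le Ce^{-\vp_j}$ by \eqref{eq:approx}. Since $u_j\ge\frac12\psi_\infty-C\ge\psi_*-C$, we conclude that $Q_1,Q_2\le C$. Thus
\begin{equation}\label{eq:second}
\log N_1+\ell^{-1}\le C\varrho,\qquad\log N_2\le C(1-\psi_*).
\end{equation}

\smallskip\noindent\textit{Step 3: Passing to the limit.}
By \eqref{eq:second}, $u_j\to\vp$ in $C^{1,\alpha}_{\mathrm{loc}}(U)$, and $\vp$ has locally bounded Laplacian on $U$. It solves a Monge--Ampère equation there with positive Hölder continuous right side. So it is $C^{2,\alpha}$ by \cite{Wang}, and smooth by Schauder theory. The first bound in \eqref{eq:second} passes to the limit. So does the identity $(\mu_{u_j})_*(v(\mu_{u_j})\omega^n)=v\cdot(\mu_0+\mu_M/j)_*\omega_j^n$. This proves \eqref{eq:soliton} on $U$. Lemma~\ref{lem:C0} gives continuity and finite energy, so \eqref{eq:soliton} holds on $Z$.

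Two bounds in \eqref{eq:est} remain. Near $Z_\infty$, \eqref{eq:flow} gives $\VE\vp=\ell(\mu_\vp)-\ell(\mu_0)\ge c/\varrho$. So $\vp+c'\log\varrho$ increases along the flow of $\VE$ until the orbit leaves a fixed neighbourhood of $Z_\infty$. Hence $\vp\le C-c'\log\varrho$. Next, start at a point where $\varrho$ is large and flow for time $t=c\varrho$. By \eqref{eq:flow}, $\GFS$ changes by a bounded amount, so $G_\vp$ increases by at most $C\log\varrho$. By convexity, $\ell(\mu_\vp)\le C\log\varrho/t\le C\varrho^{-1/2}$ at the starting point.
\end{proof}

\subsection{Geodesics of minimizers}

Let $\mathbf G$ be the group of automorphisms of $R$ that commute with $\hT$. It is linear algebraic, because $R$ is finitely generated with finite-dimensional weight spaces. It acts on $\hX$, $X$ and $Z$. The next result replaces Berndtsson's uniqueness theorem \cite{Bern,BBEGZ}, which assumes bounded potentials.

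\begin{prop}\label{prop:geod}
Let $\vp_t$ be a geodesic segment or ray in $\cE^1$ consisting of minimizers of $\cD$. Then $G_{\vp_t}=G_{\vp_0}\circ\exp(t\mathbf V)$ for some $\mathbf V\in\Lie\mathbf G$ that acts diagonally on $R$ with real eigenvalues.
\end{prop}

\begin{proof}
The function $\cL(\vp_t)$ is affine. Adding an affine function of $t$ changes $\mathbf V$ by a multiple of $\VE+V_\zeta$, so we may assume $\cL(\vp_t)=0$. Theorem~\ref{thm:reg} applies uniformly for bounded $t$. By convexity in $t$, on compact subintervals of the interior the difference quotients of $\vp_t$ are bounded by $C\log\varrho$. They solve linear elliptic equations with locally uniform coefficients, so they are bounded in $C^\infty_{\mathrm{loc}}(U)$. Fix an interior $t$, and put $\vp=\vp_t$ and $\nu=e^{-\vp}\nu_0$. The right derivative $q=\dot\vp_t$ is smooth on $U$ and satisfies
\[
\Box q=-q,\qquad\int q\,d\nu=0,\qquad|q|\le C\log\varrho .
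\]
Here $\Box$ is the linearized operator at $\vp$, which is the $\nu$-weighted Laplacian.

The cutoffs $\chi_i=\max\{1+\psi_M/i,0\}$ have compact support in $U$ and satisfy $dd^c\chi_i\ge-\omega_0/i$. By Stokes' theorem, $\int|\partial\chi_i|^2\omega_\vp^n\le C/i$. By \eqref{eq:est}, $q^2v(\mu_\vp)$ is bounded. So we may integrate by parts to get
\begin{equation}\label{eq:eigen}
\int|\bar\partial q|^2d\nu=\int q^2d\nu .
\end{equation}

Let $g\in C^\infty_c(U)$ be invariant, and put $\vp'=\vp+\ep g$ with $\ep$ small. The manifold locus of $U$ has a complete Kähler metric. So Hörmander's estimate for $(n,1)$-forms with values in $L$ \cite{Dem} gives
\begin{equation}\label{eq:poinc}
\min_{a\in\C}\int|q-a|^2e^{-\vp'}\nu_0\le\int|\bar\partial q|^2_{\omega_{\vp'}}e^{-\vp'}\nu_0 .
\end{equation}
Here we use that invariant $L^2$ holomorphic functions on this locus are constant. Indeed they extend to $U$, and then define invariant holomorphic functions on $X$.

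By \eqref{eq:eigen}, equality holds in \eqref{eq:poinc} at $\ep=0$. Differentiating in $\ep$ gives, with $\Xi=\nabla^{1,0}q$,
\[
\int\big(g_{i\bar j}\,\Xi^i\overline{\Xi^j}+g\,(|\Xi|^2-q^2)\big)\,d\nu=0 .
\]
Locally write $\nu=e^{-\Phi}$, so that $\omega_\vp=dd^c\Phi$, and put $\delta_i=\partial_i-\Phi_i$. Then $\delta_i\Xi^i=-q$ and $\delta_{\bar j}\partial_i=\partial_i\delta_{\bar j}+\Phi_{i\bar j}$. Hence
\[
\delta_{\bar j}\delta_i(\Xi^i\overline{\Xi^j})=q^2-|\Xi|^2+|\bar\partial\Xi|^2 .
\]
So $\int g|\bar\partial\Xi|^2d\nu=0$ for all $g$, and $\Xi$ is holomorphic.

The field $\Xi$ has a unique $\hT$-invariant holomorphic lift $\widehat\Xi_t$ to $\hU$ with $\widehat\Xi_tG_{\vp_t}=q$. A holomorphic weight vector on $\hU$ of degree $m\ge0$ extends to a section of $-mK_X$, and is algebraic by GAGA and expansion at the vertex of $Y$. So $\widehat\Xi_t$ preserves each $R_{m,\alpha}$ and lies in $\Lie\mathbf G$. It is measurable and locally bounded in $t$. Integrating its real part from an interior time $a$ gives $G_{\vp_t}=G_{\vp_a}\circ g_t$ with $g_t\in\mathbf G$.

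The stabilizer $\mathbf K$ of $G_{\vp_a}$ is compact, since it preserves the $L^2$ norms that $\vp_a$ defines on the $R^k$. As $q$ is real, $\operatorname{Im}\widehat\Xi_t$ preserves $G_{\vp_t}$. Therefore $g_t$ stays in the complexification of $\mathbf K$. By the Cartan decomposition, for interior $b>a$ we have $G_{\vp_b}=G_{\vp_a}\circ\exp((b-a)\mathbf V)$ with $\mathbf V\in i\Lie\mathbf K$. The path $G_{\vp_a}\circ\exp((t-a)\mathbf V)$ is a subgeodesic along which $E_1$ is affine, so it is the geodesic on $[a,b]$. Thus $\mathbf V=\operatorname{Re}\widehat\Xi_t$ does not depend on $a$ and $b$. The endpoints follow by continuity.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{Existence}

Assume K-polystability and take $T$ maximal. By Theorems~\ref{thm:unif} and~\ref{thm:min} there is a minimizer $\vp$, to which Theorem~\ref{thm:reg} applies.

\smallskip\noindent\textit{Step 1: The metric on $X$.}
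The function $G=G_\vp$ is continuous on $\hX\setminus Y$. By \eqref{eq:est} it is strictly increasing along each orbit of $\VE$, and it tends to $-\infty$ as the orbit approaches $Y$. By convexity it tends to $+\infty$ at the other end. So each orbit meets $\Sigma=\{G=0\}$ exactly once. There is therefore a unique continuous $F$ on $\hX\setminus Y$ with $F|_\Sigma=0$ and $\VE F=1$. It is smooth on $\hU$. By Lemma~\ref{lem:twist} it defines a continuous psh metric on $-K_X$ whose curvature $\omega$ is Kähler on $X_\reg$ and solves \eqref{eq:MAX}.

Put $f=V_\xi F$ and $u=|\Xi_\xi|^2_\omega=V_\xi f$. Both maps $\Sigma\to X$ and $\Sigma\to Z\setminus Z_\infty$ are proper, so $\varrho|_\Sigma$ is a proper function on $X$. Lemma~\ref{lem:twist} and \eqref{eq:est} give
\begin{equation}\label{eq:fu}
c\varrho^{1/2}-C\le f\le C\varrho,\qquad\log(1+u)\le C\varrho\le C'(1+f^2).
\end{equation}
Since $u=V_\xi V_\xi F$ is locally bounded on $X$, the function $f$ is a locally uniform limit of the continuous functions $(F\circ\sigma^\xi_t-F)/t$. So $f$ extends continuously to $X$. It is proper and bounded below by \eqref{eq:fu}.

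\smallskip\noindent\textit{Step 2: A gradient bound.}
Let $\nu=e^{-f}\omega^n$. By Lemma~\ref{lem:twist}(3) and \eqref{eq:soliton},
\[
\int H(f)\,d\nu=c\int_PH\big(\la y,\xi\ra/\ell\big)\,\ell\,v\,d\DHm .
\]
So all moments of $f$ are finite, and $\int f\,d\nu=0$ by \eqref{eq:bary}.

The $\nu$-weighted Laplacian is $\Delta_f=\Delta_\omega-V_\xi$. Differentiating \eqref{eq:MAX} gives $\Delta_ff=-f$. By \eqref{eq:shrinker}, $\Ric_\omega(\Xi_\xi,\overline\Xi_\xi)=u-V_\xi u$, so the Bochner inequality gives $\Delta_f\log u\ge-1$ where $u>0$.

Because $\omega$ has locally bounded potentials, there are cutoffs vanishing near the singular set whose Dirichlet energies on compact sets tend to zero. They are constructed as in Proposition~\ref{prop:geod}; see also \cite[\S4]{XuZ}. This justifies the two integrations by parts below, since $f$ and $u$ are locally bounded.

For $a>0$ let $\gamma_a=\min\{1,\max\{a+1-f,0\}\}$. Pairing $\Delta_ff=-f$ with $\gamma_a$ gives
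\begin{equation}\label{eq:flux}
\int_{\{a<f<a+1\}}u\,d\nu=-\int\gamma_af\,d\nu=\int(1-\gamma_a)f\,d\nu=O(a^{-N})\quad\text{for every }N .
\end{equation}
Fix $c_1\ge1$ with $f+c_1\ge1$. Where $f\ge c_1$ and $u>0$,
\[
\Delta_f\big(\log u-2\log(f+c_1)\big)\ge-1+\frac{2f}{f+c_1}\ge0 .
\]
Choose $C_2$ so that $p=\max\{\log u-2\log(f+c_1)-C_2,\,0\}$ vanishes on $\{f\le c_1+1\}$. Then $p$ is $\Delta_f$-subharmonic, and $p\le C(1+f^2)$ by \eqref{eq:fu}. By the Caccioppoli inequality and \eqref{eq:flux},
\[
\int\gamma_a^2|\partial p|^2d\nu\le4\int p^2|\partial\gamma_a|^2d\nu\le Ca^4\int_{\{a<f<a+1\}}u\,d\nu\longrightarrow0\quad\text{as }a\to\infty .
\]
Hence $p\equiv0$, that is,
\[
|\nabla f|\le C(f+c_1).
\]
All moments of $|\nabla f|$ are therefore finite, so $(\omega,f)$ satisfies Definition~\ref{def:sing}. If $X$ is smooth, $\log(f+c_1)$ is a proper function with bounded gradient, so $\omega$ is complete. This proves Theorem~\ref{main}(1).

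\subsection{Uniqueness}

From now on $T$ is the torus generated by $\xi$, so that every shrinker is invariant.

\begin{prop}\label{prop:conv}
Every singular Kähler--Ricci shrinker corresponds, as in Lemma~\ref{lem:twist}, to a minimizer $\vp\in\cE^1$ of $\cD$.
\end{prop}

\begin{proof}
The measure $e^{-f}\omega^n$ defines a metric $e^{-\phi}$ on $-K_{X_\reg}$ with curvature $\omega$. Locally $\phi$ differs from a bounded potential by a pluriharmonic function on the regular locus, and this function extends by normality. So $\phi$ is locally bounded. Let $F$ be its cone potential. Then $V_\xi F-f$ is constant, and \eqref{eq:MAX} holds.

Choose weight vectors $s_i\in R_{m,\alpha_i}$ that generate $-mK_X$. The function $F-\frac1m\log\sum|s_i|^2$ is locally bounded on $X$. If $\eta$ is a Reeb field, the backward orbits of $V_\eta$ are relatively compact in $X$. By convexity, $V_\eta F\ge\min_i\la\alpha_i,\eta\ra/m$. Taking $\eta=\zeta$, and then $\eta=\zeta-\ep\xi$ with $\ep$ small, gives
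\[
1+V_\zeta F\ge c,\qquad V_\zeta F\ge\ep f-C .
\]
So there is a unique smooth $G$ on $\hU$ with the same zero set as $F$ and with $(\VE+V_\zeta)G=1$. It has the sign of $F$ and satisfies $|G|\le|F|/c$. It is psh by Lemma~\ref{lem:twist}, and it is negative near $Y$. Thus it extends to $G_\vp$ for some $\vp\in\cP$ that is locally bounded off $Z_\infty$. On $U$ we have $v(\mu_\vp)\omega_\vp^n=ce^{-\vp}\nu_0$.

Since $f$ is proper, $\ell(\mu_\vp)=(1+V_\zeta F)^{-1}$ tends to zero at $Z_\infty$. By \eqref{eq:flow}, for each $s>0$ the function $\vp-s\psi_\infty$ decreases along $\VE$ near $Z_\infty$. Flowing out of a small neighbourhood of $Z_\infty$ gives $\vp\ge s\psi_\infty-C_s$. In particular $e^{-\vp}\in L^p$ for all $p$. Lemma~\ref{lem:C0} now shows that $\vp\in\cE^1$. Hence $\MA_v(\vp)=\nu:=e^{\cL(\vp)-\vp}\nu_0$ on $Z$.

Let $\psi\in\cH$, and add a constant so that $\psi\ge\vp$. The geodesic $\vp_t$ from $\vp$ to $\psi$ satisfies $0\le\vp_t-\vp\le t(\psi-\vp)$. By (P1) and the inequality $e^{-x}\le1-x+x^2/2$ for $x\ge0$,
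\[
E_v(\vp_t)-E_v(\vp)\le\int(\vp_t-\vp)\,d\nu\le\cL(\vp_t)-\cL(\vp)+O(t^2).
\]
Since $\cD(\vp_t)$ is convex, $\cD(\psi)\ge\cD(\vp)$.
\end{proof}

Given two shrinkers, join the corresponding minimizers by a geodesic. By convexity it consists of minimizers. Proposition~\ref{prop:geod} gives an element of $\mathbf G$ that carries one hypersurface $\Sigma$ to the other, and hence one potential $F$ to the other. The induced automorphism of $X$ preserves $\xi$ and identifies the two metrics. This proves Theorem~\ref{main}(3).

\subsection{K-polystability}

Suppose that a shrinker exists, and let $\vp\le-1$ be the corresponding minimizer. Consider a nontrivial special test configuration, with valuation $w$ as in Proposition~\ref{prop:dict}. The ray $r_t$ differs by a bounded amount from the Fubini--Study ray of the special test configuration of $(Z,\Delta)$, linearized by the filtration of $w$. So $\cL(r_t)=tA(w)+o(t)$ by \cite{Ber}.

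Take $0\ge\vp^i\in\cH$ decreasing to $\vp$. Let $\vp^i_t\le r_t$ be the geodesic ray from $\vp^i$ that stays at bounded distance from $r_t$ \cite{Ber}. By Lemma~\ref{lem:ray}, these rays decrease to a geodesic ray $\vp_t\le r_t$ in $\cE^1$, starting from $\vp$, with
\begin{equation}\label{eq:slope}
E_g(\vp_t)=E_g(\vp)+tS_g(w).
\end{equation}
Hence $\cD(\vp)\le\cD(\vp_t)\le t\beta(w)+o(t)$. So $\beta(w)\ge0$, and the Futaki invariant is nonnegative.

Suppose that $\beta(w)=0$. Then the convex function $\cD(\vp_t)$ is constant. Proposition~\ref{prop:geod} gives $G_{\vp_t}=G_\vp\circ\exp(t\mathbf V)$. Let $s\in R^k_\alpha$ be an eigenvector, with $|s\circ\exp(t\mathbf V)|^2=e^{t\lambda}|s|^2$. For $\ep>0$, \eqref{eq:est} gives
\[
\psi:=\tfrac{1-\ep}k\log|s|^2+\ep G_\infty-\GFS\le\vp+C_\ep .
\]
Composing the cone potentials with $\exp(t\mathbf V)$ yields
\[
\psi+t\big((1-\ep)\lambda/k-C\ep\big)\le\vp_t+C_\ep\le r_t+C_\ep .
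\]
By \eqref{eq:ray}, letting $\ep\to0$, we get $w(s)\ge\lambda$. Thus $w\ge w_{\mathbf V}$ on every $R^k$, where $w_{\mathbf V}(s)$ is the smallest $\lambda$ occurring in the eigenvector decomposition of $s$.

The slope of $E_1(\vp_t)$ is the asymptotic mean $S_1(w_{\mathbf V})$ of these eigenvalues. So $S_1(w_{\mathbf V})=S_1(w)$ by \eqref{eq:slope}. If $w(s)\ge w_{\mathbf V}(s)+\gamma$ for some $s\in R^k$ and $\gamma>0$, then $w\ge w_{\mathbf V}+j\gamma$ on $s^jR^{jk}\subset R^{2jk}$. These subspaces have asymptotic relative dimension $2^{-n}$, which would give $S_1(w)>S_1(w_{\mathbf V})$. Hence $w=w_{\mathbf V}$.

The filtration \eqref{eq:filt} is therefore split by a grading of $R$, that is, by a one-parameter subgroup of $\mathbf G$. So the test configuration is a product. Suppose that it is equivariant for a larger torus. That torus and the one-parameter subgroup both lie in the stabilizer of the filtration in $\mathbf G$. After conjugating the subgroup inside this stabilizer, we may assume that they commute. The product structure is then equivariant for the larger torus. This proves Theorem~\ref{main}(2).\qed

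\section{Examples}\label{sec:ex}

\begin{proof}[Proof of Corollary~\ref{cor:toric}]
Let $T$ be the $n$-dimensional torus and let $P_X$ be the polyhedron of $-K_X$. It contains $0$ in its interior. The function $\xi\mapsto\int_{P_X}e^{-\la x,\xi\ra}dx$ is strictly convex and proper on the Reeb cone, so it has exactly one critical point. This is the only Reeb field for which the Futaki invariant vanishes on $\ft$. By Theorem~\ref{main}(2), no other Reeb field can be a soliton field.

The spaces $R_{m,\alpha}$ have dimension at most one. For a $T$-equivariant special test configuration, $\gr R$ is a domain, so the filtration is given by an additive function of the weights $(m,\alpha)$. The test configuration is therefore a product generated by an element of $\ft$. So $X$ is K-polystable for the critical Reeb field, and Theorem~\ref{main}(1) applies.
\end{proof}

\end{document}
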